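\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vi}{\mathsf{i}}
\newcommand{\vo}{\mathsf{o}}
\newcommand{\vc}{\mathsf{c}}
\newcommand{\vs}{\mathsf{s}}
\newcommand{\vm}{\mathsf{m}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
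\DeclareMathOperator{\diam}{diam}

\title[Sets of uniqueness for equations in nondivergence form]{Sets of uniqueness for singular and linear elliptic equations in nondivergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet problem for $-Pu=f\tau(u)$, where $P$ is uniformly elliptic in nondivergence form with measurable coefficients and $\tau$ is nonincreasing, for instance $\tau(u)=u^{-\gamma}$ or $\tau\equiv1$. In dimension $d\ge3$ we prove that good solutions are unique for all operators whose coefficients are continuous off a given Borel set if and only if that set has Hausdorff dimension zero. We also prove that uniqueness holds if the coefficients lie in $W^{1,p}$ for all $p<d$, and that no single exponent $p<d$ is sufficient. The counterexamples give nonuniqueness in law, from every starting point, for nondegenerate diffusions with Sobolev coefficients and no drift.
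\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the uniqueness of positive solutions of
\begin{equation}\label{pe}
\begin{cases}-Pu=f\,\tau(u)&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega.\end{cases}
\end{equation}
Throughout, $\Omega\subset\R^d$, $d\ge2$, is a bounded $C^{1,1}$ domain, $f\in L^d(\Omega)$ is nonnegative and nontrivial, and $\tau\colon(0,\infty)\to(0,\infty)$ is continuous and nonincreasing. The operator is
\[
Pu=\A\cdot\nabla^2u=\sum_{i,j}a_{ij}(x)\,\partial_{ij}u ,
\]
where $\A$ belongs to the class $\M_K$ of measurable symmetric matrix fields on $\R^d$ such that
\[
\Id\le\A(x)\le K\Id,\qquad x\in\R^d .
\]
The main examples are the singular equation, $\tau(u)=u^{-\gamma}$, and the linear one, $\tau\equiv1$. We work with \emph{good solutions}, that is, limits of solutions of equations with smooth coefficients $\A_n\to\A$; see Definition~\ref{def:good}. This is the standard class for discontinuous coefficients \cite{CEF}. For linear equations it is closely tied to viscosity solutions \cite{Jen} and to the martingale problem \cite{Kr92}.

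Singular problems of the form \eqref{pe} were studied by Crandall, Rabinowitz and Tartar \cite{CRT} and, in divergence form with integrable data, by Boccardo and Orsina \cite{BO}. Ka{\l}amajska, Pe\v{s}a and Rutkowski \cite{KPR} recently treated the nondivergence case with $\tau(u)=u^{-\gamma}$ and $f\in L^1$. They proved existence for $\A\in C^1$ with small divergence and uniqueness for $\A\in C^2$, and asked what happens for rougher matrices and general $\tau$.

For rough matrices the a~priori bounds are well understood. Even the optimal integrability exponent in the maximum principle is now known \cite{CTW,HW}. Uniqueness is much less clear, already for the linear equation. It holds if $d=2$ or under the Cordes condition \cite{Tal}, if $\A$ is continuous \cite{SV}, if $\A\in W^{1,d}$ \cite{Mir}, and if $\A\in VMO$ \cite{CFL}. It also holds if $\A$ is continuous off a closed set that is countable \cite{CEF,Kr92} or, by a theorem of Safonov \cite{Saf94}, has small Hausdorff dimension in terms of $d$ and $K$. On the other hand, Nadirashvili \cite{Nad} showed that it can fail for measurable $\A$ when $d\ge3$; see also \cite{Saf99}. To our knowledge it was not known whether uniqueness can fail when the discontinuities lie on a segment, or when $\A\in W^{1,p}$ with $p<d$. We answer both questions, and we determine all Borel sets of discontinuity that are harmless.

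The first theorem gives the positive part.

\begin{theorem}[existence and uniqueness]\label{thm:uniq}
Problem \eqref{pe} has a good solution for every $\A\in\M_K$. There is $\alpha=\alpha(d,K)\in(0,1)$ such that this solution is unique in each of the following cases:
\begin{enumerate}[label={\rm\bf(\alph*)}]
\item $\A\in W^{1,p}(\Omega)$ for some $p>d-\alpha$;
\item the restriction of $\A$ to $\overline\Omega\setminus E$ is continuous for some set $E$ with $\mathcal H^\alpha(E)=0$.
\end{enumerate}
\end{theorem}

In particular, uniqueness holds for every $K$ if $\A\in\bigcap_{p<d}W^{1,p}(\Omega)$. This covers $\nabla\A\in L^{d,\infty}$ with no smallness assumption, and such matrices need not be in $VMO$. For closed $E$ and the linear equation, case (b) is essentially Safonov's theorem. The proof, in Section~\ref{sec:uniq}, follows the circle of ideas of \cite{Kr92,Saf94} and combines it with the quasicontinuity of Sobolev functions.

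Our main result shows that neither assumption can be weakened by a fixed amount.

\begin{theorem}[nonuniqueness]\label{thm:main}
Let $d\ge3$, let $E\subset\Omega$ be a compact set of positive Hausdorff dimension, and let $\sigma\in(0,1)$. There are $K$, a compact Lebesgue null set $\Sigma\subset E$, and $\A\in\M_K$ with the following properties.
\begin{enumerate}[label={\rm\bf(\alph*)}]
\item $\A$ is smooth off $\Sigma$, $\A-\Id$ has compact support in $\Omega$, and $|\nabla^m\A|\le C_m\dist(\cdot,\Sigma)^{-m}$ for all $m\ge1$.
\item $\A\in W^{m,p}(\Omega)$ for all integers $m\geq1$ and all $p\ge1$ with $mp\le d-\sigma$.
\item For every $\tau$ there is $0\le f\in C_c(\Omega\setminus\Sigma)$, smooth if $\tau$ is smooth, for which \eqref{pe} has two different good solutions. Both arise from smooth coefficients that converge to $\A$ in all the spaces in {\rm(b)}.
\item For every $x\in\R^d$, the equation $dX_t=\sqrt{2\A(X_t)}\,dW_t$, $X_0=x$, has two weak solutions with different laws.
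\end{enumerate}
\end{theorem}

Thus the exponent $d$ is optimal in Miranda's theorem \cite{Mir}, even for good solutions. It is also optimal in Krylov's theorem on stochastic equations with $W^{1,d}$ diffusion coefficient \cite{Kr21}, even for uniqueness in law. Every Borel set of positive dimension contains a compact set of positive dimension \cite[Chapter~8]{Mat}, so the two theorems give a complete characterization.

\begin{corollary}[sets of uniqueness]
Let $d\ge3$, fix $\tau$, and let $E\subset\Omega$ be a Borel set. The following are equivalent.
\begin{enumerate}[label={\rm\bf(\roman*)}]
\item Problem \eqref{pe} has only one good solution for every $f$, every $K$, and every $\A\in\M_K$ that is continuous at each point of $\overline\Omega\setminus E$.
\item $E$ has Hausdorff dimension zero.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. As in \cite{Nad,Saf99}, a change of the coefficients at a very small scale is made visible at scale one. The mechanism is different, and it has three parts.
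\begin{enumerate}[label={\rm\bf\arabic*)}]
\item A diffusion without drift can imitate a Markov chain with small error. We use thin tubes in which it moves almost along a line, joined by variants of the radial operator of Gilbarg and Serrin \cite{GS}. The assumption $d\ge3$ allows the tubes to avoid one another.
\item In a tree of cubes that meet $E$, each cube acts as an almost fair coin. It produces its outcome by running a gambler's ruin game with the coins of its children. This is a recursive Markov chain in the sense of \cite{EY}. Restoring a weak signal by combining many copies of it is an idea of von Neumann \cite{vN}.
\item A cube with $k$ children multiplies a small bias by a factor of order $k$. Positive dimension supplies enough branching to make up for long stretches without it. The bias is then far smaller than the errors in 1), so we measure it by the potential of a nonnegative function, which rules out cancellation.
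\end{enumerate}

Section~\ref{prelimin} collects the notation and the known estimates that we use. Section~\ref{sec:final} contains remarks and open problems.

\section{Preliminaries}\label{prelimin}

\subsection{General notation}

We write $B(x,r)$ for an open ball, $\mathcal H^\alpha$ for Hausdorff measure, and $\osc_Su=\sup_Su-\inf_Su$. The operators with matrices $\A_n,\A',\A^+$ are denoted by $P_n,P',P^+$.

For continuous $\A\in\M_K$ and $h\in L^d(\Omega)$, let $G_{\A}h\in W^{2,d}(\Omega)$ be the solution of $-Pu=h$ vanishing on $\partial\Omega$ \cite[Theorem~9.15]{GT}.

For smooth $\A$, let $(X_t,\PP_x)$ be the diffusion with generator $P$, and let $T_U$ be its exit time from an open set $U$. We use the strong Markov property and Dynkin's formula. We also use that, for bounded $U$ and bounded Borel $g$, the function $x\mapsto\EE_xg(X_{T_U})$ solves $Pu=0$ in $U$.

\subsection{Known estimates}

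The following facts are in \cite[Sections~9.1 and 9.7--9.9]{GT}. Their constants depend on $\A$ only through $K$.

The Aleksandrov--Bakelman--Pucci (ABP) estimate states that, for bounded open $U$ and $u\in W^{2,d}_{loc}(U)\cap C(\overline U)$,
\[
\sup_Uu\le\sup_{\partial U}u+C\diam U\,\|(Pu)_-\|_{L^d(U)}.
\]
By the Krylov--Safonov theory, nonnegative solutions of $Pu=0$ satisfy the Harnack inequality, and nonnegative supersolutions satisfy the weak Harnack inequality. Solutions of $Pu=h\in L^d$ satisfy interior H\"older estimates. The functions $G_{\A}h$ with $\|h\|_{L^d}\le1$ are uniformly bounded and equicontinuous on $\overline\Omega$. Finally, an exterior ball barrier gives $|G_{\A}h|\le C\|h\|_\infty\dist(\cdot,\partial\Omega)$.

\subsection{Notion of solution}

An \emph{approximation} of $\A\in\M_K$ is a sequence of smooth $\A_n\in\M_K$ that converges to $\A$ almost everywhere in $\Omega$.

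\begin{definition}[good solution]\label{def:good}
Let $u\in C(\overline\Omega)$ be positive in $\Omega$ and zero on $\partial\Omega$. It is a \emph{good solution of \eqref{pe} along} an approximation $(\A_n)$ if there are $u_n\in W^{2,d}_{loc}(\Omega)$ such that $u_n\to u$ locally uniformly and $-P_nu_n\to f\tau(u)$ in $L^d_{loc}(\Omega)$. It is a \emph{good solution} if this holds for some approximation.
\end{definition}

\section{Proof of Theorem~\ref{thm:uniq}. The existence and uniqueness result}\label{sec:uniq}

\subsection{Three auxiliary lemmas}

\begin{lemma}[existence along a given approximation]\label{lem:exist}
For every approximation $(\A_n)$ there are $u_n\ge0$ with $u_n=G_{\A_n}\big(f\tau(u_n+\frac1n)\big)$. A subsequence converges uniformly to a good solution along the corresponding subsequence of $(\A_n)$. Moreover, the functions $G_{\A_n}f$ are bounded below on each compact subset of $\Omega$ by a positive constant independent of $n$.
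\end{lemma}

\begin{proof}
We begin with the last claim. Choose $c>0$ and a set $Z$ of positive measure with $f\ge c\mathbf 1_Z$. In a ball $B=B(x_1,r)\subset\Omega$, the ABP estimate gives
\[
G_{\A_n}\mathbf 1_Z\ge\frac{r^2-|x-x_1|^2}{2dK}-Cr|B\setminus Z|^{1/d}.
\]
If $x_1$ is a density point of $Z$ and $r$ is small, the right-hand side has a positive lower bound on $B(x_1,r/2)$. The weak Harnack inequality spreads this bound to compact sets.

The functions $u_n$ exist by the Schauder fixed point theorem in $C(\overline\Omega)$. The maximum principle on $\{u_n>t\}$ gives $u_n\le t+\tau(t)G_{\A_n}f$ for every $t>0$. So $u_n\le C_1$, and the $u_n$ are uniformly small near $\partial\Omega$. Also $u_n\ge\tau(C_1+1)G_{\A_n}f$, so $|P_nu_n|\le Cf$ on each compact set. Hence $(u_n)$ is equicontinuous on $\overline\Omega$, and we conclude by dominated convergence.
\end{proof}

The next lemma is a quantitative form of one-point uniqueness, in the spirit of \cite{Kr92,Saf94}.

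\begin{lemma}[changing the coefficients in one ball]\label{lem:ball}
There are $\alpha=\alpha(d,K)\in(0,1)$ and $C=C(d,K,\Omega)$ such that, if $\A,\A'\in\M_K$ are smooth and agree outside a ball of radius $r$, then
\[
\|G_{\A}h-G_{\A'}h\|_\infty\le Cr^\alpha\|h\|_\infty .
\]
\end{lemma}

\begin{proof}
Write $B_t=B(x_0,t)$, where $B_r$ is the given ball.

\emph{Step 1.} Let $R\ge16r$. Let $\varphi$ solve $P\varphi=0$ in $B_R\setminus\overline{B_r}$, with $\varphi=0$ on $\partial B_r$ and $\varphi=1$ on $\partial B_R$. Put $\varphi_0=\min_{\partial B_{2r}}\varphi$. We claim that, for some $\alpha_0=\alpha_0(d,K)>0$, every solution $y\in C(\overline{B_R})$ of $Py=0$ in $B_R$ satisfies
\begin{equation}\label{eq:oscphi}
\osc_{B_{2r}}y\le C(r/R)^{\alpha_0}\varphi_0\osc_{B_R}y .
\end{equation}
We may assume $y(x_0)=0$ and $\osc_{B_R}y\le1$. Put $q(t)=\max_{\partial B_t}|y|/\varphi$. For $2r\le t\le R$, comparison gives
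\[
\inf_{B_r}y-q(t)\varphi\le y\le\sup_{B_r}y+q(t)\varphi\quad\text{in }\overline{B_t}\setminus B_r .
\]
By the Harnack inequality, $\varphi\le C\varphi_0$ on $\partial B_{2r}$ and $\osc_{B_r}y\le\vartheta\osc_{B_{2r}}y$ with $\vartheta=\vartheta(d,K)<1$. Hence
\begin{equation}\label{eq:q}
q(2r)\varphi_0\le\osc_{B_{2r}}y\le Cq(t)\varphi_0,\qquad 2r\le t\le R .
\end{equation}
Taking $t=R$ and using the maximum principle, we get $q\le C$ on $[2r,R]$.

Now let $4r\le t\le R/2$ and $\bar q=\max\{q(t/2),q(2t)\}$. The solutions $\bar q\varphi\pm y$ are nonnegative in $B_{2t}\setminus B_{t/2}$. By the maximum principle, $y$ vanishes somewhere on $\partial B_t$. The Harnack inequality therefore gives $\bar q\varphi\pm y\ge c\bar q\varphi$ on $\partial B_t$, that is, $q(t)\le(1-c)\bar q$. Iterating, $q(\sqrt{2rR})\le C(r/R)^{\alpha_0}$. Together with \eqref{eq:q} this proves \eqref{eq:oscphi}. Since $P'=P$ outside $B_r$, the claim also holds for $P'$ with the same $\varphi_0$.

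\emph{Step 2.} Put $\alpha=\alpha_0/(2+\alpha_0)$ and $R=r^\alpha$, so that $(r/R)^{\alpha_0}=R^2$. We may assume that $\|h\|_\infty\le1$ and that $r$ is small. The difference $w=G_{\A}h-G_{\A'}h$ solves $Pw=0$ in $\Omega\setminus\overline{B_r}$. If $\overline{B_R}\not\subset\Omega$, then $|w|\le CR$ on $\Omega\cap\overline{B_r}$, and hence everywhere.

Otherwise we may assume that $h=0$ in $B_R$, at a cost of $CR$ by the ABP estimate. Then $\osc_{B_{2r}}w\le CR^2\varphi_0$ by Step~1. Suppose that $b=\max_{\partial B_r}w>0$. For each unit vector $e$, comparison gives
\[
w(x)\le b\Big(1-\frac{(x-x_0)\cdot e-r}{\diam\Omega}\Big)\quad\text{in }\Omega\setminus B_r .
\]
So $b-w\ge cbR$ on $\partial B_R$, and thus $b-w\ge cbR\varphi$ in $B_R\setminus B_r$. On $\partial B_{2r}$ this yields $cbR\varphi_0\le CR^2\varphi_0$, that is, $b\le CR$. The same applies to $-w$. The maximum principle outside $B_r$ and the oscillation bound inside give $|w|\le CR$.
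\end{proof}

\begin{lemma}[uniqueness for the linear problem]\label{lem:linear}
Let $\A$ satisfy {\rm(a)} or {\rm(b)} of Theorem~\ref{thm:uniq}, with $\alpha$ from Lemma~\ref{lem:ball}. Let $h\in L^d(\Omega)$ and $g\in C(\partial\Omega)$. For every approximation $(\A_n)$, the solutions of $-P_ny_n=h$, $y_n|_{\partial\Omega}=g$, converge uniformly. The limit does not depend on the approximation.
\end{lemma}

\begin{proof}
Fix $\ep>0$. We claim that there are countably many balls $B_i=B(x_i,r_i)$ with $\sum r_i^\alpha<\ep$ and a continuous $\widetilde\A\in\M_K$ such that $\A=\widetilde\A$ a.e.\ in $\Omega\setminus\bigcup B_i$.

In case (b), cover $E$ by such balls, apply the Tietze theorem, and project onto the convex set of admissible matrices. In case (a) we use a standard argument, cf.~\cite{Mal}. Extend $\A|_\Omega$ to $W^{1,p}(\R^d)$. Let $Z$ be the set of $x$ such that $\int_{B(x,r)}|\nabla\A|^p>\lambda r^\alpha$ for some $r\le1$. For large $\lambda$, the Vitali lemma covers $Z$ by balls as required. For $x\notin Z$, the mean oscillation of $\A$ on $B(x,r)$ is at most $C_\lambda r^{1-(d-\alpha)/p}$, by the Poincar\'e inequality. So $\A$ is H\"older continuous on the set of its Lebesgue points outside $Z$. We extend and project as before.

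Let $g=0$ and $\|h\|_\infty\le1$. Take an approximation $(\widetilde\A_n)$ of $\widetilde\A$ and cutoffs $0\le\zeta_i\le1$ that equal $1$ on $B_i$ and are supported in $B(x_i,2r_i)$. Put
\[
\A_{n,k}=\widetilde\A_n+(\A_n-\widetilde\A_n)\prod_{i\le k}(1-\zeta_i)\in\M_K .
\]
Applying Lemma~\ref{lem:ball} to consecutive values of $k$ gives $\|G_{\A_n}h-G_{\A_{n,n}}h\|_\infty\le C\ep$. Since $\A_{n,n}\to\widetilde\A$ a.e., the ABP estimate gives
\[
\|G_{\A_{n,n}}h-G_{\widetilde\A}h\|_\infty\le C\|(\A_{n,n}-\widetilde\A)\cdot\nabla^2G_{\widetilde\A}h\|_{L^d}\to0 .
\]
As $\ep$ is arbitrary and $\widetilde\A$ does not depend on $(\A_n)$, the lemma holds in this case. It extends to $h\in L^d$ by the ABP estimate. For smooth $g$ on $\R^d$ we have $y_n=g+G_{\A_n}(h+P_ng)$, where $P_ng\to Pg$ in $L^d$. Continuous $g$ are handled by the maximum principle.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniq}}

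Existence is Lemma~\ref{lem:exist}. Let $u,u'$ be good solutions along $(\A_n)$ and $(\A_n')$, with approximating functions $u_n,u_n'$. Suppose that $\max(u-u')=2b>0$. Choose a smooth domain $\Omega'$ with $O:=\{u-u'>b\}\Subset\Omega'\Subset\Omega$.

Solve the linear problem in $\Omega'$ with right-hand side $f\tau(u)$ and boundary values $u$. The solutions for $P_n$ converge to $u$, by the ABP estimate. By Lemma~\ref{lem:linear} in $\Omega'$, so do the solutions $y_n$ for $P_n'$. In $O$ we have $\tau(u)\le\tau(u')$, so $(P_n'(y_n-u_n'))_-\to0$ in $L^d(O)$. The ABP estimate gives $u-u'\le b$ in $O$, a contradiction. \qed

\section{Proof of Theorem~\ref{thm:main}. The nonuniqueness result}\label{sec:main}

\subsection{Three auxiliary lemmas}

The coefficients will be assembled from two kinds of pieces, which we call funnels and wires.

Let $z\in\R^d$ and $0<\theta\le\frac14$. Take finitely many unit vectors, called \emph{inlets}, with mutual angles larger than $6\theta$. The closed cones with apex $z$, with these axes and with half-angle $\theta$ are the \emph{free cones}. Let $\Gamma$ be the union of the corresponding cones of half-angle $2\theta$, and let $\nu(x)=(x-z)/|x-z|$. A \emph{funnel} with radii $a<r$ is a matrix field $K_0\chi\,\nu\otimes\nu$, where $0\le\chi\le1$ is smooth, equals $1$ on $\{a\le|x-z|\le r\}\setminus\Gamma$, and vanishes on the free cones and outside $\{a/2<|x-z|<2r\}$.

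\begin{lemma}[funnels]\label{lem:funnel}
Let $K_0$ be large in terms of $d$ and $\theta$. Let $U\subset\{a<|x-z|<r\}$ be open. Let $\A$ be smooth and uniformly elliptic, with $\A=\Id+K_0\nu\otimes\nu$ in $U\setminus\Gamma$. Then
\[
\PP_x(|X_{T_U}-z|=r)\le(2|x-z|/r)^{1/2},\qquad x\in U .
\]
\end{lemma}

Note that the bound does not depend on the values of $\A$ in $\Gamma$.

\begin{proof}
Let $z=0$. For each inlet $e$, take a cutoff $\zeta_e$ on the sphere that equals $1$ within angle $2\theta$ of $e$ and vanishes beyond angle $3\theta$. Put
\[
H(x)=|x|\Big(1-\sum_e\zeta_e(\nu)(1-\nu\cdot e)\Big),\qquad\phi=\sqrt H .
\]
Then $|x|/2\le H\le|x|$. In each cone of $\Gamma$ the function $\phi=\sqrt{x\cdot e}$ is concave, so $P\phi\le0$ there. By homogeneity, $\nu\otimes\nu\cdot\nabla^2\phi=-\phi/(4|x|^2)$ and $\Delta\phi\le C(d,\theta)\phi/|x|^2$. So $P\phi\le0$ in all of $U$ if $K_0\ge4C(d,\theta)$. The claim follows from $\EE_x\phi(X_{T_U})\le\phi(x)$.
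\end{proof}

Next consider a segment of length $L$ with direction $e$. Use coordinates $(\xi,y)\in\R\times\R^{d-1}$ in which it is $[0,L]\times\{0\}$. Its \emph{tube} and \emph{cylinder} of width $\eta$ are
\[
\T=\{0\le\xi\le L,\ |y|\le\eta\},\qquad Z=\{0<\xi<L,\ |y|<2\eta\}.
\]
A \emph{wire} is a matrix field $M\chi\,e\otimes e$, where $0\le\chi\le1$ is smooth, equals $1$ on $\T\cap\{|y|\le\eta'\}$, and vanishes outside $\{-\eta<\xi<L+\eta,\ |y|<\eta\}$. Here $M$ and $\eta'<\eta$ are given by the next lemma.

\begin{lemma}[wires]\label{lem:wire}
Let $\ep\in(0,1)$. One can choose $\eta'/\eta$ and $M$, depending only on $d,K_0,\ep$ and an upper bound for $L/\eta$, so that the following holds. Suppose that $\A$ is smooth and $\A=\A_0+M\chi e\otimes e$ in $Z$, with $\Id\le\A_0\le(1+K_0)\Id$. Then the diffusion started at $(\xi,y)\in\T$ leaves $Z$ through the base at $L$ with probability at least $\xi/L-2\ep$, and through the base at $0$ with probability at least $1-\xi/L-2\ep$.
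\end{lemma}

\begin{proof}
By scaling let $\eta=1$. Put $\Lambda=d(1+K_0)$ and
\[
\Phi(t)=\ep+\frac{1-t^{1-\Lambda}}{1-2^{1-\Lambda}},\qquad\eta'\le t\le2,
\]
where $\eta'<1$ is defined by $\Phi(\eta')=\ep/2$. Extend $\Phi$ smoothly to $[0,\eta']$, with values in $[0,\ep]$ and constant near $0$. Let $\psi=\Phi(|y|)+\ep(1-\xi^2/L^2)$.

For $|y|\ge\eta'$ we have $\Phi''\le0\le\Phi'$, and so $P\psi\le\Phi''+\Lambda\Phi'/|y|=0$. For $|y|\le\eta'$ we have $P\psi\le C-2\ep M/L^2\le0$ if $M$ is large. Moreover, $\psi\ge0$ in $Z$, $\psi\ge1$ on $\{|y|=2\}$, and $\psi\le2\ep$ on $\T$. Hence the probability of a lateral exit is at most $2\ep$. Since the coordinate $\xi$ is a martingale, the claim follows.
\end{proof}

We use half-open cubes $Q$ with centre $x_Q$ and side $\ell_Q$. If $1/\rho\geq 2$ is an integer, each cube splits into $\rho^{-d}$ subcubes of side $\rho\ell_Q$.

\begin{lemma}[a tree of cubes]\label{lem:tree}
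There is $\beta=\beta(E,d)>0$ with the following property. Given $N\ge2$ and $L\ge1$, for all small $\rho$ there is an infinite tree of cubes meeting $E$, with arbitrarily small root $Q_*$, such that:
\begin{enumerate}[label={\rm\bf(\roman*)}]
\item each cube $Q$ has either one or $N$ children, which are subcubes with centres at mutual distance at least $L\rho\ell_Q$;
\item among the first $l$ cubes of any path from the root, at least $\beta l-C$ have $N$ children, where $C$ does not depend on the path or on $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Frostman's lemma \cite[Theorem~8.8]{Mat}, there are $s>0$ and a nonzero measure $\mu$ on $E$ with $\mu(Q)\le\ell_Q^s$ for all cubes. Take any small $Q_*$ with $\mu(Q_*)>0$.

Call a subcube $Q'$ of $Q$ heavy if $\mu(Q')\ge\rho^{d+1}\mu(Q)$. The heavy subcubes carry at least half of $\mu(Q)$. If $N$ of them are separated as in (i), take these as the children of $Q$. Otherwise there are at most $N(2L+1)^d$ heavy subcubes. For small $\rho$, one of them then has measure at least $\rho^{s/2}\mu(Q)$, and we take it as the only child.

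If $k$ of the first $l$ cubes of a path branch, then $\rho^{(d+1)k+sl/2}\mu(Q_*)\le\rho^{sl}\ell_{Q_*}^s$. This gives (ii) with $\beta=s/(2d+2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection*{Explanation of the strategy}

For each $n\geq1$ we cut the tree at generation $n$ and call the cubes of that generation \emph{leaves}. We construct smooth $\A_n,\A_n^+\in\M_K$, with $K$ independent of $n$, that differ only near the leaves. We show that their Green operators stay a fixed distance apart, and then let $n\to\infty$. Until the last step $n$ is fixed and omitted from the notation. No constant depends on it.

\subsubsection{Choice of the constants}

Fix an odd $N\ge3$ with $N^\beta\ge18$. Let $\ep>0$ be small in terms of $N$, with $1/\ep$ an even integer. The constants in $O(\cdot)$ below are absolute, and those in $O_N(\cdot)$ depend only on $N$. So this choice of $\ep$ can be made before all the following ones.

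Let $D\geq10$ be large in terms of $d$ and $N$, and put
\[
R=20d/\ep,\qquad R_1=22R/\ep^2,\qquad R_2=DR_1,\qquad R_3=2R_2/\ep .
\]
Apply Lemma~\ref{lem:tree} with $L=3R_3$, taking $\rho$ and $Q_*$ so small that
\begin{equation}\label{eq:rho}
\rho R_3\le\tfrac12,\qquad N\rho^\sigma\le\tfrac12,\qquad B(x_{Q_*},R_3\ell_{Q_*})\Subset\Omega .
\end{equation}
The \emph{frame} of $Q$ means the coordinates $(x-x_Q)/\ell_Q$. We put $B_Q=B(x_Q,R\ell_Q)$, and we call $\overline B(x_Q,3R_1\ell_Q)$ the \emph{shield} of $Q$.

\subsubsection{A circuit of segments}

We construct a finite set of points called \emph{vertices}. Each vertex $z$ lies on its own segment $I_z=[z^-,z^+]$, with
\[
z=t_zz^++(1-t_z)z^-,\qquad 0<t_z<1 .
\]
There are two kinds of segments. In an \emph{arrow} $z\to z^+$ we have $t_z=1-\ep$, and $z^-$ is not a vertex. In a \emph{coin} both endpoints are vertices. A \emph{link} $z\leadsto z'$ is a pair of arrows $z\to z''\to z'$, where $z''$ is a new vertex.

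In the frame of $Q$, put
\begin{gather*}
\vi=2de_3,\qquad\vo_0=3de_3,\qquad\vo_1=4de_3,\qquad\vo_2=-10Re_1,\\
\vi^*=\vi+R_2e_1,\qquad\vo_0^*=\vo_0+R_2e_1,\qquad\vo_1^*=\vo_1+R_2e_1,\qquad\vo_2^*=\vo_2+R_2e_2 .
\end{gather*}
We write $\vi(Q)$, $\vo_j(Q)$, and so on when the cube matters. All these points are vertices, except for the three points $\vo_j^*(Q_*)$. The \emph{casing} of $Q$ consists of the four disjoint arrows $\vi^*\to\vi$ and $\vo_j\to\vo_j^*$, $j=0,1,2$. The vertex $\vi$ is the entrance, $\vo_0$ and $\vo_1$ are the two exits, and $\vo_2$ is a \emph{drain} that will collect stray paths.

The casing lies in $B(0,R_3)$ and misses $\overline B(0,d)$. By \eqref{eq:rho} and Lemma~\ref{lem:tree}(i), the casings and shields of different children lie in disjoint balls inside $B(0,d)$.

Let $Q$ have children $Q_1,\dots,Q_k$, where $k\in\{1,N\}$, and put $k_0=(k+1)/2$. Write
\[
\vs_0=\vo_0(Q),\qquad\vs_i=\vi^*(Q_i)\ \ (1\le i\le k),\qquad\vs_{k+1}=\vo_1(Q).
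\]
The \emph{network} of $Q$ depends on two parameters, $t\in[\frac12,1-\ep]\cap\ep\mathbb Z$ and $j\in\{0,1\}$. It consists of a coin $I_{\vc}$ with $t_{\vc}=t$, and of the links
\begin{gather*}
\vi(Q)\leadsto\vc,\qquad\vc^+\leadsto\vs_{k_0},\qquad\vc^-\leadsto\vo_j(Q),\\
\vo_1^*(Q_i)\leadsto\vs_{i+1},\qquad\vo_0^*(Q_i)\leadsto\vs_{i-1},\qquad\vo_2^*(Q_i)\leadsto\vo_0^*(Q_i)\qquad(1\le i\le k).
\end{gather*}
The network of a leaf consists of a coin with $t=\frac12$ and the links $\vi\leadsto\vc$, $\vc^+\leadsto\vo_1$, $\vc^-\leadsto\vo_0$.

We now position these segments in the frame of $Q$. Put the coin in $B(0,5d)\setminus B(0,2d)$, disjoint from the casing. Then add the links $z\leadsto z'$ one at a time. The points $z,z'$ lie in $B(0,5d)$, at distance at least $R_2\rho$ from the centres of the children, whose shields have radius $3R_1\rho$. So the set of $z''\in B(0,5d)$ for which the line $zz''$ or $z''z'$ meets one of these shields has measure at most $C(d)N/D$. This is less than $|B(0,5d)|$ for large $D$.

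Choose $z''$ outside this set and off the line $zz'$. Also choose it outside each affine subspace spanned by $z$ or $z'$ together with a segment already present in the network or in the casings of $Q$ and its children. These subspaces have dimension at most $2$, so they are null sets because $d\ge3$. The resulting network lies in $B(0,15d/\ep)\Subset B_Q$.

The \emph{type} of $Q$ consists of the positions of its children in its frame and the pair $(t,j)$. Leaves form one more type. There are finitely many types, and we fix one network for each.

Let $\ell_z=\ell_Q$ if $I_z$ belongs to the casing or network of $Q$. Since there are finitely many types, and networks avoid the shields of the children, there is $c_0\in(0,1)$ with the following properties.
\begin{itemize}
\item $|z-z^\pm|\ge c_0\ell_z$ and $|I_z|\le\ell_z/c_0$.
\item Two different segments $I_z,I_{z'}$ either are at distance at least $c_0\max\{\ell_z,\ell_{z'}\}$, or meet at a single vertex, which belongs to both $\{z,z^\pm\}$ and $\{z',z'^\pm\}$. In the second case their lines form an angle of at least $c_0$, and $\rho\le\ell_z/\ell_{z'}\le1/\rho$.
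\item The network of $Q$ is at distance at least $c_0\ell_Q$ from the shields of its children.
\end{itemize}

\subsubsection{The coefficients}

Take $K_0\ge2$ so that Lemma~\ref{lem:funnel} holds for $\theta=c_0/10$ and for $\theta=\frac14$. We choose small constants $r,r',r'',\eta$, in this order, and let $\A$ be $\Id$ plus the sum of the following fields.
\begin{enumerate}[label={\rm\bf\arabic*)}]
\item At each drain $\vo_2(Q)$, a funnel with inlet $e_1$, with $\theta=\frac14$, and with radii $\eta\ell_Q<R_1\ell_Q$. It is supported in the shield of $Q$. Its free cone contains $B(x_Q,2R\ell_Q)$ and the arrow $\vi^*\to\vi$.
\item At every other vertex $z$, a funnel with $\theta=c_0/10$ and radii $\eta\ell_z<r\ell_z$. Its inlets point along the segments that end at $z$. We take $r\le\ep c_0/10$ and put
\[
C_z=\overline B(z,\ep^2r\ell_z/2).
\]
\item On each segment that ends at a vertex $z$, a \emph{mixer}. This is a funnel centred at the point $\vm$ of the segment with $|\vm-z|=\ep^2r\ell_z/4$. It has one inlet, pointing away from $z$, it has $\theta=\frac14$, and its radii are $r''\ell_z<r'\ell_z$. We choose $r'$ so that $B(\vm,2r'\ell_z)$ lies in $C_z$ and in a free cone of $z$. By the Krylov--Safonov estimate we choose $r''$ so that
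\begin{equation}\label{eq:mix}
\osc_{\overline B(\vm,r''\ell_z)}u\le\ep\osc_{B(\vm,\ep^2r'\ell_z/8)}u
\end{equation}
whenever $u$ solves a homogeneous equation with a matrix from $\M_{1+K_0}$ in the larger ball.
\item On each segment $I_z$, a wire of width $\eta\ell_z$. Before placing it, we shorten $I_z$ at each end that is a vertex $z'$, so that it stops at distance $\ep^2r'\ell_{z'}/4$ before the centre of the mixer. The tube of this wire is denoted by $\T_z$.
\end{enumerate}
All cutoffs are rescaled copies of finitely many fixed functions.

The three properties of the circuit imply the following when $r$ and $\eta$ are small. At each point at most one funnel is nonzero. The cylinder and the support of a wire meet the support of no other wire. An incoming wire lies in a free cone while it is in the ball of its mixer or of the vertex it approaches. Consequently $\A\in\M_K$ with $K=1+K_0+M$, and Lemma~\ref{lem:wire} applies to every wire.

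Also, Lemma~\ref{lem:funnel} applies to $B(z,r\ell_z)\setminus\T_z$ when $z$ is not a drain, to the annulus between the two radii of each mixer, and to
\[
U_Q=B(\vo_2(Q),R_1\ell_Q)\setminus\big(\T_{\vo_0(Q)}\cup\T_{\vo_1(Q)}\cup\T_{\vo_2(Q)}\big).
\]
Indeed, in each of these sets all the other fields vanish outside the free cones of the funnel in question.

\subsubsection{The diffusion follows the circuit}\label{sec:follow}

Let $S'$ and $S''$ be disjoint sets. We say that $X$ \emph{passes from $S$ to $(S',S'')$ with probabilities $(t,1-t)$ within $V$} if the following holds. There is a stopping time $T$, up to which $X$ stays in a fixed compact subset of $V$, such that
\[
\PP_x(X_T\in S')\ge t-O(\ep),\qquad\PP_x(X_T\in S'')\ge1-t-O(\ep),\qquad x\in S .
\]
If $t=1$ we say that $X$ passes from $S$ to $S'$. Passages can be composed by the strong Markov property.

Suppose that $Pu=0$ in an open set containing $V$, and that $u$ is within $\delta$ of a constant $u'$ on $S'$ and of a constant $u''$ on $S''$. Then $u(x)=\EE_xu(X_T)$ gives
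\begin{equation}\label{eq:pass}
u=tu'+(1-t)u''+O\big(\delta+\ep\osc_Vu\big)\quad\text{on }S .
\end{equation}

Let $\mathcal N_z$ be the closure of the union of $B(z,r\ell_z)$, the cylinder of the wire on $I_z$, and the balls $B(\vm,r'\ell_{z'})$ of the mixers on $I_z$.

\begin{lemma}[motion along one segment]\label{lem:segment}
Let $z$ be a vertex such that $z^+$ is also a vertex. Let $S=\T_z\cap\overline B(z,\ep|I_z|)$ or, if $z$ is not a drain, $S=C_z$. Within $\mathcal N_z$, the diffusion passes from $S$ to $C_{z^+}$ if $I_z$ is an arrow, and to $(C_{z^+},C_{z^-})$ with probabilities $(t_z,1-t_z)$ if $I_z$ is a coin. If $z$ is not a drain and $Pu=0$ near $\mathcal N_z$, then
\begin{equation}\label{eq:const}
\osc_{C_z}u=O\big(\ep\osc_{\mathcal N_z}u\big).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:funnel}, the diffusion started in $C_z$ hits $\T_z$ before leaving $\overline B(z,r\ell_z)$ with probability at least $1-\ep$. On $\T_z\cap\overline B(z,\ep|I_z|)$ we have $\xi/L=t_z+O(\ep)$, when $\xi$ increases towards $z^+$. By Lemma~\ref{lem:wire}, the two bases are therefore reached with probabilities $t_z+O(\ep)$ and $1-t_z+O(\ep)$.

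A base next to a vertex $z'$ lies in $B(\vm,\ep^2r'\ell_{z'}/2)$. By Lemma~\ref{lem:funnel}, the diffusion goes from there to $\overline B(\vm,r''\ell_{z'})\subset C_{z'}$ with probability at least $1-\ep$. This proves the first claim, even with these small balls as targets. No wire meets the larger ball in \eqref{eq:mix}, so \eqref{eq:const} follows from \eqref{eq:mix} and \eqref{eq:pass}.
\end{proof}

Put $T_Q=T_{U_Q}$, $V_Q=B_Q\cap U_Q$, and
\[
p_Q(x)=\PP_x\big(X_{T_Q}\in\T_{\vo_1(Q)}\big).
\]
This function solves $Pp_Q=0$ in $U_Q$. Since $U_Q$ lies in the shield of $Q$, it depends only on the types of $Q$ and its descendants. We have $B_Q\subset B(\vo_2(Q),11R\ell_Q)$, so Lemma~\ref{lem:funnel} for the drain gives
\begin{equation}\label{eq:drain}
\PP_x\big(X_{T_Q}\in\T_{\vo_0(Q)}\cup\T_{\vo_1(Q)}\cup\T_{\vo_2(Q)}\big)\ge1-\ep,\qquad x\in B_Q .
\end{equation}
This holds no matter what happens at the smaller scales. By Lemma~\ref{lem:funnel} at $\vo_0,\vo_1$, and by \eqref{eq:const},
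\begin{equation}\label{eq:p}
|p_Q-j|\le\ep\ \text{ on }C_{\vo_j(Q)}\quad(j=0,1),\qquad\osc_{C_{\vi(Q)}}p_Q=O(\ep).
\end{equation}

Let $Q$ have children $Q_1,\dots,Q_k$ and parameters $(t,j)$. Put
\[
S_0=C_{\vo_0(Q)},\qquad S_i=C_{\vi(Q_i)},\qquad S_{k+1}=C_{\vo_1(Q)},\qquad p_i=p_{Q_i}(\vi(Q_i)).
\]
The closures of $U_{Q_i}$ and $B_{Q_i}$ lie in $V_Q$. Applying Lemma~\ref{lem:segment} at most six times in a row, we obtain the following passages within $V_Q$.
\begin{enumerate}[label={\rm(P\arabic*)}]
\item From $\T_{\vo_1(Q_i)}\cap\overline{U_{Q_i}\cup B_{Q_i}}$ to $C_{\vo_1^*(Q_i)}$, and from the corresponding parts of $\T_{\vo_0(Q_i)}$ and $\T_{\vo_2(Q_i)}$ to $C_{\vo_0^*(Q_i)}$. Here we use that these arrows have $\ep|I_z|=R_2\ell_{Q_i}\geq2R_1\ell_{Q_i}$.
\item From $C_{\vo_1^*(Q_i)}$ to $S_{i+1}$, and from $C_{\vo_0^*(Q_i)}$ to $S_{i-1}$.
\item From $C_{\vi(Q)}$ to $(S_{k_0},C_{\vo_j(Q)})$ with probabilities $(t,1-t)$.
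\item From $S_i$ to $(S_{i+1},S_{i-1})$ with probabilities $(p_i,1-p_i)$, at a time $T\ge T_{Q_i}$. This combines \eqref{eq:drain}, \eqref{eq:p}, (P1) and (P2).
\end{enumerate}

\subsubsection{Making the cubes fair}

We choose the parameters $(t,j)$, from the leaves to the root, so that
\begin{equation}\label{eq:fair}
\big|p_Q(\vi(Q))-\tfrac12\big|\le\sqrt\ep\qquad\text{for every }Q .
\end{equation}
For a leaf, the left-hand side is $O(\ep)$ by Lemma~\ref{lem:segment}, \eqref{eq:pass} and \eqref{eq:p}.

Suppose that \eqref{eq:fair} holds for the children of $Q$. Let $(q_i)$ solve
\begin{equation}\label{eq:ruin}
q_i=p_iq_{i+1}+(1-p_i)q_{i-1}\quad(1\le i\le k),\qquad q_0=0,\quad q_{k+1}=1 .
\end{equation}
Since $p_i\in[\frac14,\frac34]$, this system has an inverse bounded in terms of $N$. For any $(t,j)$, the numbers $p_Q(\vi(Q_i))$ satisfy \eqref{eq:ruin} up to $O(\ep)$, by (P4), \eqref{eq:pass}, \eqref{eq:const} and \eqref{eq:p}. So (P3) gives
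\[
p_Q(\vi(Q))=tq_{k_0}+(1-t)j+O_N(\ep).
\]
Take $j=0$ if $q_{k_0}\ge\frac12$, and $j=1$ otherwise. Then some admissible $t$ brings $tq_{k_0}+(1-t)j$ within $\ep$ of $\frac12$. This proves \eqref{eq:fair} and completes the definition of $\A=\A_n$.

\subsubsection{A solution that separates the exits of every cube}

Let $v=p_{Q_*}$. We claim that for each $Q$ there are $a_Q\in\R$ and $b_Q>0$ such that $v_Q=(v-a_Q)/b_Q$ satisfies
\begin{equation}\label{eq:adapted}
-\sqrt\ep\le v_Q\le1+\sqrt\ep\ \text{ on }B_Q,\qquad|v_Q-j|\le\sqrt\ep\ \text{ on }C_{\vo_j(Q)}\quad(j=0,1).
\end{equation}
For the root take $a_{Q_*}=0$ and $b_{Q_*}=1$.

Assume \eqref{eq:adapted} for a cube $Q$ with children $Q_1,\dots,Q_k$, and define
\[
a_{Q_i}=v(\vo_0^*(Q_i)),\qquad b_{Q_i}=v(\vo_1^*(Q_i))-v(\vo_0^*(Q_i)).
\]
By (P4), \eqref{eq:const} and \eqref{eq:fair}, the numbers $v_Q(\vi(Q_i))$ satisfy \eqref{eq:ruin} with all $p_i$ replaced by $\frac12$, up to $O(\sqrt\ep)$. Hence $v_Q=i/(k+1)+O_N(\sqrt\ep)$ on $S_i$ for $0\le i\le k+1$. By (P2),
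\begin{equation}\label{eq:b}
b_{Q_i}=\Big(\frac2{k+1}+O_N(\sqrt\ep)\Big)b_Q\ge\frac{b_Q}{k+1}.
\end{equation}
By (P1) and \eqref{eq:const}, $v=a_{Q_i}+b_{Q_i}+O(\ep b_Q)$ on the first piece of tube in (P1), and $v=a_{Q_i}+O(\ep b_Q)$ on the other two. Thus \eqref{eq:drain} gives
\begin{equation}\label{eq:v}
v(x)=\EE_xv(X_{T_{Q_i}})=a_{Q_i}+b_{Q_i}p_{Q_i}(x)+O(\ep b_Q),\qquad x\in B_{Q_i}.
\end{equation}
So $v_{Q_i}=p_{Q_i}+O_N(\ep)$ on $B_{Q_i}$. By \eqref{eq:p}, this proves \eqref{eq:adapted} for $Q_i$.

\subsubsection{Perturbation in the leaves}

In the frame of a leaf $Q$, the restriction of $\A$ to $B(0,R)$ is a fixed smooth field. Let $\mathcal F$ be the set of solutions of $Py=0$ in $B(0,R)$ with $-1\le y\le2$ and $y(\vo_1)-y(\vo_0)\ge\frac12$. By the Schauder estimates, $\mathcal F$ is compact in $C^\infty_{loc}$. By \eqref{eq:adapted}, $v_Q\in\mathcal F$.

Let $O=B(\vm,r''/2)$, where $\vm$ is the centre of the mixer next to $\vi$. Then $\A=\Id$ in $O$. Fix a nonzero $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$. For every $y\in\mathcal F$ we have $\zeta|\nabla^2y|^2\not\equiv0$. Otherwise $y$ would be affine on an open set, hence on $B(0,R)$ by unique continuation for elliptic equations with smooth coefficients \cite{Aro}. Its oscillation would then be at least $R/d>3$, which is impossible.

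Choose $c_1>0$ with $c_1|\nabla^2y|\le1$ in $O$ for all $y\in\mathcal F$. In the ball $O$ of each leaf $Q$, in its frame, put
\[
\A^+=\Id+\zeta\,(\Id+c_1\nabla^2v_Q),
\]
and put $\A^+=\A$ elsewhere. Then $\A^+\in\M_K$ is smooth, and $P^+v_Q=c_1\zeta|\nabla^2v_Q|^2$ in $O$. Hence
\[
F:=P^+v\ge0\quad\text{in }U_{Q_*},
\]
and $F$ vanishes outside the balls $O$.

Each $O$ lies in a free cone and inside the inner radius of a mixer. It misses all cylinders, and $\Id\le\A^+\le3\Id$ there. So everything in Section~\ref{sec:follow} remains true for $\A^+$. We mark the corresponding objects by $+$. Define
\[
w_Q(x)=\EE_x^+\int_0^{T_Q}F(X_t)\,dt\ge0,\qquad g_Q=\inf_{C_{\vi(Q)}}w_Q,\qquad\delta_Q=\frac{g_Q}{b_Q}.
\]

For a leaf, $w_Q/b_Q$ dominates, in the frame of $Q$, the solution of $-P^+w=c_1\zeta|\nabla^2v_Q|^2$ in $B(\vi,r)$ with zero boundary values. This solution is positive on $C_{\vi}$ and depends continuously on $v_Q\in\mathcal F$. By compactness,
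\begin{equation}\label{eq:leaf}
\delta_Q\ge c_2>0\qquad\text{for every leaf }Q .
\end{equation}

\subsubsection{Amplification}

The following estimate is the central point of the proof.

\begin{lemma}[growth of the bias]
There is $c_3=c_3(N)>0$ such that, for every $Q$ with children $Q_1,\dots,Q_k$,
\[
\delta_Q\ge\min\Big\{c_3,\ \frac{k+1}{18}\min_i\delta_{Q_i}\Big\}.
\]
\end{lemma}

\begin{proof}
Put $W_i=\inf_{S_i}w_Q\ge0$ and $\lambda=\frac12(N+1)^{-2}$. Since $F\ge0$ and $t\ge\frac12$, (P3) gives $g_Q\ge W_{k_0}/3$. The stopping time in (P4) satisfies $T_{Q_i}\le T\le T_Q$, so
\[
w_Q(x)\ge w_{Q_i}(x)+\EE_x^+w_Q(X_T),\qquad x\in S_i,\quad 1\le i\le k .
\]
In particular $W_i\ge g_{Q_i}$. Call $i$ \emph{balanced} if $|p_i^+-\frac12|\le\lambda/2$. For such $i$ and small $\ep$ we get
\begin{equation}\label{eq:W}
W_i\ge g_{Q_i}+\big(\tfrac12-\lambda\big)(W_{i-1}+W_{i+1}).
\end{equation}

\emph{Case 1: all indices are balanced.} The numbers $s_i=\sin\frac{\pi i}{k+1}$ vanish for $i=0$ and $i=k+1$, and
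\[
s_i-\big(\tfrac12-\lambda\big)(s_{i-1}+s_{i+1})\le2\lambda+\frac{\pi^2}{2(k+1)^2}\le\frac6{(k+1)^2}.
\]
By \eqref{eq:W} and the discrete maximum principle, $W_i\ge\frac16(k+1)^2s_i\min_lg_{Q_l}$. Since $s_{k_0}=1$, \eqref{eq:b} yields $\delta_Q\ge\frac{k+1}{18}\min_l\delta_{Q_l}$.

\emph{Case 2: some index is not balanced.} Let $i$ be such an index nearest to $k_0$. By Dynkin's formula, $w_{Q_i}(x)=\EE_x^+v(X_{T_{Q_i}})-v(x)$. We evaluate this expectation as in \eqref{eq:v}, using \eqref{eq:drain} for $\A^+$, and obtain
\[
w_{Q_i}=b_{Q_i}\,(p_{Q_i}^+-p_{Q_i})+O(\ep b_Q)\quad\text{on }B_{Q_i}.
\]
By \eqref{eq:p} and \eqref{eq:fair}, $|p_{Q_i}^+-p_{Q_i}|\ge\lambda/3$ on $S_i$. Since $w_{Q_i}\ge0$, it follows from \eqref{eq:b} that $g_{Q_i}\ge\lambda b_Q/(4N+4)$. Applying \eqref{eq:W} at the balanced indices leading from $k_0$ to $i$, we get $W_{k_0}\ge4^{-N}g_{Q_i}$. Hence $\delta_Q\ge c_3(N)$.
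\end{proof}

Apply the lemma repeatedly, starting at the root, until the minimum equals $c_3$ or a leaf is reached. By \eqref{eq:leaf}, Lemma~\ref{lem:tree}(ii) and $N^\beta\ge18$,
\begin{equation}\label{eq:root}
g_{Q_*}=\delta_{Q_*}\ge\min\{c_2,c_3\}\inf_{l\ge0}18^{-l}N^{\beta l-C}=:c_4>0 .
\end{equation}

\subsubsection{Passage to the limit}

We restore the index $n$. Let $\Sigma$ be the intersection, over all generations $l$, of the unions of the closed cubes of generation $l$. It is a compact subset of $E$, and it is a null set by \eqref{eq:rho}.

\emph{Proof of {\rm(a)} and {\rm(b)}.} Pass to a subsequence along which the type of each cube is eventually constant. On each compact subset of $\R^d\setminus\Sigma$, the fields $\A_n$ and $\A_n^+$ are then eventually equal to one and the same field, which we call $\A$. Put $\A=\Id$ on $\Sigma$.

On the part of $B_Q$ outside the balls $B_{Q_i}$ of the children, we have
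\[
|\nabla^m\A_n|+|\nabla^m\A_n^+|\le C_m\ell_Q^{-m},\qquad\dist(\cdot,\Sigma)\le C\ell_Q .
\]
Outside $B_{Q_*}$ these fields are smooth and independent of $n$, and they equal $\Id$ off a compact subset of $\Omega$. This gives (a). If $mp\le d-\sigma$, the integral of $|\nabla^m\A_n|^p+|\nabla^m\A_n^+|^p$ over the balls $B_Q$ of generation $l\le n$ is at most $C\sum_{i\ge l}(N\rho^\sigma)^i\le C2^{-l}$. So both sequences converge to $\A$ in $W^{m,p}(\Omega)$, which gives (b).

\emph{Two Green operators.} By equicontinuity and the ABP estimate, along a further subsequence the uniform limits
\[
Gh=\lim G_{\A_n}h,\qquad G^+h=\lim G_{\A_n^+}h
\]
exist for all $h\in L^d(\Omega)$. Take $\psi\in C_c^\infty(U_{Q_*})$ equal to $1$ on the balls $B_Q$ of the first generation, and put $h_n=-P_n(\psi v_n)$. These functions are supported in a fixed compact subset of $\Omega\setminus\Sigma$. By the Schauder estimates we may assume that they converge uniformly to some $h\in C_c^\infty(\Omega\setminus\Sigma)$.

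Extend $F_n$ by zero. Since $-P_n^+(\psi v_n)=h_n-F_n$, we have
\[
G_{\A_n^+}h_n-G_{\A_n}h_n=G_{\A_n^+}F_n .
\]
The right-hand sides are nonnegative supersolutions, and they converge uniformly. By \eqref{eq:root} they are at least $c_4$ on the ball $C_{\vi(Q_*)}$. The weak Harnack inequality gives
\begin{equation}\label{eq:two}
G^+h>Gh\quad\text{everywhere in }\Omega .
\end{equation}

\emph{Proof of {\rm(c)}.} Write $h$ as a difference of two nonnegative functions in $C_c^\infty(\Omega\setminus\Sigma)$. One of them, say $h_0$, satisfies $Gh_0\ne G^+h_0$. The function $u=Gh_0$ is positive by Lemma~\ref{lem:exist}, and it is smooth in $\Omega\setminus\Sigma$. Put $f=h_0/\tau(u)$. Then $u$ is a good solution of \eqref{pe} along $(\A_n)$.

Lemma~\ref{lem:exist} gives a good solution $u^+$ along a subsequence of $(\A_n^+)$. Since $f$ has compact support, it satisfies $u^+=G^+(f\tau(u^+))$. If $u^+=u$, then $Gh_0=G^+h_0$, which is false.

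\emph{Proof of {\rm(d)}.} The derivation of \eqref{eq:two} works equally well if $\Omega$ is replaced by a ball $B$ that contains $\Omega$ and the given point $x$. The laws of the diffusions with generators $P_n$ started at $x$ are tight. By Krylov's estimate, every limit point is the law of a weak solution with diffusion coefficient $\sqrt{2\A}$ \cite[Chapter~2, Section~6]{Kr80}. The same holds for $P_n^+$.

A uniformly nondegenerate diffusion leaves $\overline B$ immediately after reaching $\partial B$. So $T_B$ is almost surely a continuous functional of the path under the limit laws. The exit times also have uniformly bounded second moments. Hence the expectation of $\int_0^{T_B}h(X_t)\,dt$ equals $Gh(x)$ under the first limit law and $G^+h(x)$ under the second. By \eqref{eq:two}, these laws are different. \qed

\section{Final discussion}\label{sec:final}

\begin{remark}[the class of solutions]
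In larger classes, uniqueness fails for a much simpler reason \cite{GS}. Let $\A=\Id+K_0\,x\otimes x/|x|^2$ with $K_0>d-2$, and let $\kappa=1-\frac{d-1}{1+K_0}$. Then $1-|x|^\kappa$ solves $Pu=0$ almost everywhere in the unit ball and vanishes on its boundary. This function violates the maximum principle, so it is not a limit of solutions with smooth coefficients. By Theorem~\ref{thm:uniq}, good solutions for this operator are unique. In Theorem~\ref{thm:main}, by contrast, both solutions are such limits.
\end{remark}

\begin{remark}[the data]
We assume $f\in L^d$ in order to have estimates that do not depend on the regularity of $\A$. The $L^1$ data of \cite{KPR} are therefore not covered by Theorem~\ref{thm:uniq}. The counterexample for $\tau(u)=u^{-\gamma}$ has $f\in C_c^\infty(\Omega)$.
\end{remark}

\begin{problem}
For $d\ge3$, let $p(d,K)$ be the infimum of those $p\geq1$ for which good solutions are unique for all $\A\in\M_K\cap W^{1,p}(\Omega)$. Theorems~\ref{thm:uniq} and~\ref{thm:main} show that $p(d,K)<d$ and that $p(d,K)\to d$ as $K\to\infty$. At what rate does this happen?
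\end{problem}

\begin{problem}
Our construction needs a very large $K$. What is the smallest ellipticity ratio for which uniqueness can fail?
\end{problem}

\end{document}
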